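\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CP}{\mathsf{CP}}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Prep}{\mathbb S}
\newcommand{\restr}{\mathbin{\upharpoonright}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}

\title[Baumgartner--Hajnal at a supercompact cardinal]
{The Baumgartner--Hajnal theorem at a supercompact cardinal}
\author{Claude}
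\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every supercompact cardinal $\kappa$ satisfies
$\kappa^+\to(\alpha)^2_m$ for all $\alpha<\kappa^+$ and $m<\omega$.
The theorem of Foreman and Hajnal gave this relation for a bounded set
of ordinals $\alpha$. For colorings with fewer than $\kappa$ colors, we
obtain sets of every order type below $\kappa^+$ on which only countably
many colors occur. We first force both conclusions. After a preparation,
an iteration of Hechler-type orders makes any $\kappa^+$ subsets of
$\alpha$ have at most $\kappa$ traces on some set of order type $\alpha$.
Each step is guided by fewer than $\kappa$ complete ultrafilters. We then
recover homogeneous sets in the ground model from those in the extension.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

The Baumgartner--Hajnal theorem says that a finite coloring of the pairs
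of countable ordinals has homogeneous sets of all countable order types.
We show that the theorem remains true when $\omega$ is replaced by a
supercompact cardinal.

\begin{definition}
Let $c:[\lambda]^2\to\mu$. A set $H\subseteq\lambda$ is
\emph{$i$-homogeneous} if $c$ has constant value $i$ on $[H]^2$. We write
\[
 \lambda\longrightarrow(\alpha)^2_\mu
\]
if every such $c$ has an $i$-homogeneous set of order type $\alpha$ for
some $i<\mu$.
\end{definition}

If $\kappa^{<\kappa}=\kappa$, the Erd\H{o}s--Rado theorem \cite{ER} gives
$\kappa^+\to(\kappa+1)^2_m$ for finite $m$. The problem of replacing
$\kappa+1$ by an arbitrary $\alpha<\kappa^+$ goes back to Erd\H{o}s and
Hajnal \cite{EH}; see \cite{HL} for its history. Baumgartner and Hajnal
\cite{BH} solved it for $\kappa=\omega$ using Martin's axiom and
absoluteness, and Galvin \cite{Galvin} found a direct proof. For
uncountable $\kappa$, Baumgartner, Hajnal and Todor\v{c}evi\'c \cite{BHT}
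reached $\kappa+\xi$ when $2^{|\xi|}<\kappa$. For measurable $\kappa$,
Foreman and Hajnal \cite{FH} reached every $\alpha$ below a certain large
ordinal $\Omega(\kappa)<\kappa^+$. To our knowledge, the relation for all
$\alpha<\kappa^+$ was not known to hold at any uncountable $\kappa$, even
consistently and with two colors.

\begin{theorem}\label{thm:main}
Let $\kappa$ be supercompact and let $\alpha<\kappa^+$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\kappa^+\to(\alpha)^2_m$ for every $m<\omega$.
\item If $\mu<\kappa$ and $c:[\kappa^+]^2\to\mu$, there is
$H\subseteq\kappa^+$ of order type $\alpha$ such that $c''[H]^2$ is
countable.
\end{enumerate}
\end{theorem}

No assumption on cardinal arithmetic is made, so the theorem applies in
particular under GCH. In (2), ``countable'' cannot be replaced by
``finite''. By the Milner--Rado paradox \cite{MR}, every $y<\kappa^+$ has
a partition into sets $A^y_n$, $n<\omega$, of order type at most the
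ordinal power $\kappa^n$. Give $\{x,y\}$ the color $n$ when $x\in A^y_n$.
Then every set of order type $\kappa^\omega+1$ has infinitely many colors.

The proof passes through the following principle.

\begin{definition}\label{def:capture}
A set $X$ \emph{captures} a family of sets $\F$ if
\[
 |\{A\cap X:A\in\F\}|\leq\kappa.
\]
Let $\CP(\kappa)$ assert that $\kappa$ is strongly inaccessible and that,
for all $\alpha<\kappa^+$, every $\F\subseteq\mathcal P(\alpha)$ of size
at most $\kappa^+$ is captured by a subset of $\alpha$ of order type
$\alpha$.
\end{definition}

\begin{theorem}\label{thm:combinatorial}
$\CP(\kappa)$ implies both conclusions of Theorem~\ref{thm:main} for
every $\alpha<\kappa^+$.
\end{theorem}

Capture allows the Erd\H{o}s--Rado construction to be run with blocks of
size $\kappa$ in place of points. If a block lies in an elementary
submodel containing $\kappa$ pointwise and has only $\kappa$ traces, then
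the model also contains the trace of each point outside it.

In the next two statements, $\kappa$ is supercompact and $\Prep$ is its
Laver preparation, recalled in Fact~\ref{fact:laver}.

\begin{theorem}\label{thm:forcing}
In the extension by $\Prep$ there is a ${<}\kappa$-directed closed,
$\kappa^+$-cc order which forces $\CP(\kappa)$.
\end{theorem}

The plan of this construction is taken from Fernandes's work on amenable
$C$-sequences \cite[Sections~7--9]{Fernandes}. There a preparation keeps
$\kappa$ weakly compact along a Hechler iteration. A $C$-sequence of the
final model is found in an intermediate model, where compactness lets a
Hechler generic capture it. We apply this plan to families of subsets of
an ordinal, and the new difficulty is to retain the order type. For
$\alpha=\kappa$ it suffices to diagonalize one measure, as in the known
models with a large splitting number at $\kappa$; see \cite{Zapletal}.
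For $\kappa^\omega\leq\alpha<\kappa^+$, the Milner--Rado paradox puts a
set of smaller order type in every countably complete ultrafilter on
$\alpha$. We use Kunen's lemma on ordinals moved by ultrapowers
\cite{Kunen} to find fewer than $\kappa$ many $\kappa$-complete
ultrafilters whose common members all have order type $\alpha$.

The last ingredient removes the forcing from the conclusion.

\begin{theorem}\label{thm:descent}
For every $\alpha<\kappa^+$ there is $\alpha^\dagger<\kappa^+$ with the
following property. Let $R\subseteq[\kappa^+]^2$ belong to $V$, and let
$\dot\PP$ be an $\Prep$-name for a ${<}\kappa$-closed order. If some
condition of $\Prep*\dot\PP$ forces that there is a set $H$ of order type
$\alpha^\dagger$ with $[H]^2\subseteq R$, then $V$ contains such a set of
order type $\alpha$.
\end{theorem}

For the closed factor this is the absoluteness argument of \cite{BH}.
For the preparation, we choose conditions forcing points into $H$ and
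separate their supports so that any two are compatible.

Section~\ref{sec:conventions} contains conventions and a pigeonhole lemma
for ordinals. Section~\ref{sec:prehomogeneous} proves
Theorem~\ref{thm:combinatorial}.
Sections~\ref{sec:ultrafilters}--\ref{sec:iteration} lead to
Theorem~\ref{thm:forcing}, and Section~\ref{sec:descent} proves
Theorem~\ref{thm:descent}. The three results are combined in
Section~\ref{sec:conclusion}.

\section{Order types and conventions}\label{sec:conventions}

Throughout, $\kappa$ is strongly inaccessible, and \emph{small} means of
cardinality less than $\kappa$. For sets of ordinals, $A<B$ means that
every member of $A$ is below every member of $B$. We write $c(x,y)$ for
$c(\{x,y\})$ when $x<y$.

The \emph{indecomposable} ordinals are the ordinal powers of $\omega$.
If a set has indecomposable order type $\tau$, then so does each of its
nonempty final segments, and so does some piece of any finite partition.
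Every $\alpha$ with $1<\alpha<\kappa^+$ can be written as
\begin{equation}\label{eq:sum}
 \alpha=\sum_{\xi<\chi}\gamma_\xi,\qquad
 \chi\leq\kappa,\quad\gamma_\xi<\alpha.
\end{equation}
Take $\chi=2$ if $\alpha$ is decomposable and $\chi=\cf(\alpha)$
otherwise. Thus $\chi<\kappa$ unless $\alpha$ is indecomposable of
cofinality $\kappa$.

\begin{definition}
An ordinal $\tau<\kappa^+$ is \emph{robust} if it is indecomposable, has
cofinality $\kappa$, and every function from $\tau$ into a small set
takes only countably many values on some subset of order type $\tau$.
\end{definition}

The next lemma is related to the partition theorem of Komj\'ath and
Shelah for scattered orders \cite{KS}. To keep the bound below
$\kappa^+$ we use ranks in the manner of Galvin and Hajnal \cite{GH}.

\begin{lemma}\label{lem:robust}
The robust ordinals are unbounded in $\kappa^+$.
\end{lemma}
\begin{proof}
Fix $0<\rho<\kappa^+$. For $\nu<\kappa$, let $I_\nu$ be the small set of
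all countable subsets of $\nu$. For $f,g:I_\nu\to\rho$, put
\[
 f\prec_\nu g\quad\Longleftrightarrow\quad
 (\exists\eta<\nu)(\forall a\in I_\nu)\,
       [\eta\in a\ \Longrightarrow\ f(a)<g(a)].
\]
This relation is well-founded. Indeed, a descending sequence with
witnesses $\eta_n$, evaluated at $a=\{\eta_n:n<\omega\}$, would be a
descending sequence of ordinals. Its field has size at most
$\kappa^{<\kappa}=\kappa$. We may therefore choose $\rho^*<\kappa^+$
greater than the height of $\prec_\nu$ for every $\nu<\kappa$.

We claim that every $\pi:\rho^*\to\nu$ has
$\otp(\pi^{-1}[a])\geq\rho$ for some $a\in I_\nu$. Otherwise
\[
 f_x(a)=\otp(\pi^{-1}[a]\cap x)\qquad(x<\rho^*)
\]
defines functions into $\rho$. For $x<y$, the ordinal $\pi(x)$ witnesses
$f_x\prec_\nu f_y$. Hence $\prec_\nu$ has height at least $\rho^*$,
a contradiction.

The indecomposable ordinals closed under $\rho\mapsto\rho^*$ contain a
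club in $\kappa^+$. Let $\tau$ be any one of cofinality $\kappa$, and let
$\pi:\tau\to\nu$ with $\nu<\kappa$. By the claim, the order types of the
sets $\pi^{-1}[a]$, $a\in I_\nu$, have supremum $\tau$. Since
$|I_\nu|<\cf(\tau)$, one of them equals $\tau$.
\end{proof}

In forcing, $q\leq p$ means that $q$ is stronger. Conditions in an
iteration are partial functions, and $q\leq p$ includes the requirement
$\dom(p)\subseteq\dom(q)$. Iterands are given by full names.
An iteration of length $\kappa$ has \emph{Easton support} if the allowed
domains are the sets whose intersection with each inaccessible
$\beta\leq\kappa$ is bounded in $\beta$. We use Laver's theorem
\cite{Laver}, with the preparation taken to be trivial except at
inaccessible stages; see also \cite{Cummings}.

\begin{fact}\label{fact:laver}
Let $\kappa$ be supercompact. There is an Easton-support iteration
$\langle\Prep_\beta:\beta\leq\kappa\rangle$, with $\Prep_\beta$ small for
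$\beta<\kappa$, such that $\Prep=\Prep_\kappa$ is countably closed,
$\kappa$-cc and of size $\kappa$. Moreover, $\kappa$ is supercompact
after $\Prep*\dot\PP$ whenever $\dot\PP$ is forced to be
${<}\kappa$-directed closed.
\end{fact}

\section{Prehomogeneous sets}\label{sec:prehomogeneous}

In this section, fix $\mu<\kappa$ and $c:[\kappa^+]^2\to\mu$.

\begin{definition}\label{def:prehomogeneous}
We define \emph{prehomogeneous} subsets of $\kappa^+$ and their ranks by
recursion. Sets with at most one element are prehomogeneous of rank $0$.
For $r>0$, a set $H$ is prehomogeneous of rank at most $r$ if it is the
union of a sequence of sets $H_\xi$, called its \emph{blocks}, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H_\xi<H_\zeta$ whenever $\xi<\zeta$;
\item each $H_\xi$ is prehomogeneous of rank less than $r$;
\item for each $x\in H_\xi$, the function $c(x,\cdot)$ is constant on
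$\bigcup_{\zeta>\xi}H_\zeta$.
\end{enumerate}
\end{definition}

Blocks may be empty. Induction on rank shows that subsets of a
prehomogeneous set $H$ are prehomogeneous, and that
\begin{equation}\label{eq:finite}
 w_H(x)=\{c(x,y):y\in H,\ x<y\}\quad\text{is finite for every }x\in H.
\end{equation}

The following proof is modeled on the elementary-submodel proof of the
Erd\H{o}s--Rado theorem in \cite{BHT}.

\begin{lemma}\label{lem:prehomogeneous}
Assume $\CP(\kappa)$. For every $\alpha<\kappa^+$, every unbounded
$S\subseteq\kappa^+$ contains a prehomogeneous set of order type $\alpha$.
\end{lemma}
\begin{proof}
For bounded $H\subseteq\kappa^+$, put
\[
 T(H)=\{c(\cdot,z)\restr H:H\subseteq z<\kappa^+\}.
\]
Every such $H$ has a subset $H'$ of the same order type with
$|T(H')|\leq\kappa$. To see this, identify $H$ with its order type and
let $H'$ capture the sets $\{x\in H:c(x,z)=i\}$, for $H\subseteq z$ and
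$i<\mu$. Then $|T(H')|\leq\kappa^\mu=\kappa$.

We now induct on $\alpha$, for all $S$ at once. The case $\alpha\leq1$
is trivial. Otherwise write $\alpha$ as in \eqref{eq:sum}. For a
sufficiently large regular $\Theta$, choose $M\prec H(\Theta)$ with
\[
 |M|=\kappa,\qquad\kappa+1\subseteq M,\qquad{}^{<\kappa}M\subseteq M,
 \qquad c,S,\langle\gamma_\xi:\xi<\chi\rangle\in M.
\]
Every member of $M$ of size at most $\kappa$ is a subset of $M$.
Fix $y\in S\setminus M$; it lies above all members of $M\cap\kappa^+$.
We recursively choose prehomogeneous sets $H_\xi\in M$ of order type
$\gamma_\xi$ such that $t_\xi=c(\cdot,y)\restr H_\xi$ belongs to $M$.

At stage $\xi<\chi$, both $K=\bigcup_{\zeta<\xi}H_\zeta$ and
$t=\bigcup_{\zeta<\xi}t_\zeta$ belong to $M$, by closure. So does
\[
 S_\xi=\{z\in S:K\subseteq z\ \wedge\ c(\cdot,z)\restr K=t\}.
\]
Since $y\in S_\xi\setminus M$, this set is unbounded in $\kappa^+$.
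The induction hypothesis and the first paragraph give a prehomogeneous
$H_\xi\subseteq S_\xi$ of order type $\gamma_\xi$ with
$|T(H_\xi)|\leq\kappa$. By elementarity we may take $H_\xi\in M$.
Then $t_\xi\in T(H_\xi)\subseteq M$, and the recursion continues.

If $\xi<\zeta$, $x\in H_\xi$ and $z\in H_\zeta$, then $x<z$ and
$c(x,z)=c(x,y)$. Hence $\bigcup_{\xi<\chi}H_\xi$ is prehomogeneous, and
its order type is $\alpha$.
\end{proof}

\begin{lemma}\label{lem:homogeneous}
Suppose $\mu=m$ is finite. For every
$\vec\alpha=\langle\alpha_i:i<m\rangle$ with entries below $\kappa^+$,
there is $\tau(\vec\alpha)<\kappa^+$ such that every prehomogeneous set
of order type $\tau(\vec\alpha)$ contains, for some $i<m$, an
$i$-homogeneous set of order type $\alpha_i$.
\end{lemma}
\begin{proof}
Induct on $\vec\alpha$ in the coordinatewise order. If some
$\alpha_i\leq1$, take $\tau(\vec\alpha)=1$. Otherwise let
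$\tau=\tau(\vec\alpha)<\kappa^+$ be indecomposable, of cofinality
$\kappa$, and greater than $\tau(\vec\beta)$ for each of the at most
$\kappa$ predecessors $\vec\beta$ of $\vec\alpha$.

Suppose that $H$ is a counterexample of order type $\tau$ and of least
rank. By minimality, each of its blocks has order type less than $\tau$,
so no nonempty block is a final segment of $H$. For $x\in H$, let $o(x)$
be the constant value of $c(x,\cdot)$ on the later blocks. There is
$i<m$ such that $H'=\{x\in H:o(x)=i\}$ has order type $\tau$.

Write $\alpha_i=\sum_{\xi<\chi}\gamma_\xi$ as in \eqref{eq:sum}.
We choose $i$-homogeneous sets $K_\xi\subseteq H'$ of order type
$\gamma_\xi$, each bounded in $H$. At stage $\xi$, the earlier sets lie
below some $x\in H$, because $\cf(\tau)=\kappa$. The part of $H'$ above
the block of $x$ has order type $\tau$. Let $J$ be its initial segment of
order type $\tau(\vec\beta)$, where $\vec\beta$ is obtained from
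$\vec\alpha$ by replacing $\alpha_i$ with $\gamma_\xi$. Since $H$ is a
counterexample, the induction hypothesis applied to $J$ must produce an
$i$-homogeneous set of order type $\gamma_\xi$. Call it $K_\xi$.

For $\xi<\zeta$, all blocks meeting $K_\xi$ precede all blocks meeting
$K_\zeta$. Thus $\bigcup_{\xi<\chi}K_\xi$ is $i$-homogeneous of order
type $\alpha_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:combinatorial}]
For (1), Lemma~\ref{lem:prehomogeneous} gives a prehomogeneous set of
order type $\tau(\alpha,\ldots,\alpha)$, and
Lemma~\ref{lem:homogeneous} applies. For (2), take a prehomogeneous set
$H$ of robust order type $\tau\geq\alpha$. By \eqref{eq:finite}, $w_H$
maps $H$ into the small set $[\mu]^{<\omega}$. It therefore takes
countably many values on some $H'\subseteq H$ of order type $\tau$.
The union of these values is countable and contains $c''[H']^2$.
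\end{proof}

\section{Ultrafilters and sets of full order type}\label{sec:ultrafilters}

Ultrafilters are allowed to be principal. A countably complete
ultrafilter $W$ on a set $I$ \emph{fixes} an ordinal $\rho$ if the
ultrapower ${}^I\rho/W$ has order type $\rho$. Otherwise its order type
is larger, and $W$ \emph{moves} $\rho$.

For measures on measurable cardinals, the following lemma is due to Kunen
\cite{Kunen}. See \cite{Shelah} for extensions of this kind. We give a
proof of the form we use.

\begin{lemma}\label{lem:kunen}
For every ordinal $\alpha$ there is an uncountable cardinal
$\theta<\kappa$ such that every $\theta$-complete ultrafilter on a small
set fixes $\alpha$.
\end{lemma}
\begin{proof}
Otherwise there are countably complete ultrafilters $W_n$ on small sets
$I_n$, all moving $\alpha$, such that $W_n$ is $|I_k|^+$-complete whenever
$k<n<\omega$.

For $k<n$, every $A\subseteq I_k\times I_n$ contains or is disjoint from
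a rectangle $B\times C$ with $B\in W_k$ and $C\in W_n$. Indeed, after
replacing $A$ by its complement if necessary, the set $B$ of those $s$
whose section $A_s$ lies in $W_n$ belongs to $W_k$. Take
$C=\bigcap_{s\in B}A_s$. It follows that the two iterated products of
$W_k$ and $W_n$ are the same ultrafilter on $I_k\times I_n$. Hence, for
every function $f$ from $I_k$ to the nonzero ordinals,
\begin{equation}\label{eq:commute}
 {}^{I_n}\Bigl(\prod_{s\in I_k}f(s)/W_k\Bigr)\Big/W_n
 \ \cong\
 \prod_{s\in I_k}\bigl({}^{I_n}f(s)/W_n\bigr)\Big/W_k.
\end{equation}
Both sides are the order of functions $h$ with $h(s,t)<f(s)$, taken
modulo that ultrafilter.

Let $\rho$ be the least ordinal moved by infinitely many $W_n$, and fix
$k$ such that $W_k$ moves $\rho$. The element in position $\rho$ of
${}^{I_k}\rho/W_k$ is represented by some $f$ with $0<f(s)<\rho$ for all
$s$. Thus $\prod_s f(s)/W_k$ has order type $\rho$. By minimality, each
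$f(s)$ is fixed by $W_n$ for all $n$ beyond some $l(s)<\omega$.
By countable completeness, $l(s)$ has a constant value $l$ on a set in
$W_k$. For $n>\max\{k,l\}$, the right side of \eqref{eq:commute}
therefore has order type $\rho$. So all these $W_n$ fix $\rho$,
a contradiction.
\end{proof}

Recall that an ultrafilter on a family $I$ of subsets of $D$ is
\emph{fine} if it contains $\{a\in I:u\in a\}$ for each $u\in D$.

\begin{lemma}\label{lem:fine}
Let $\pi:\rho\to D$, and let $W$ be a fine, countably complete ultrafilter
on $I\subseteq\mathcal P(D)$ which fixes the ordinal $\rho$. Then
$\otp(\pi^{-1}[a])=\rho$ for some $a\in I$.
\end{lemma}
\begin{proof}
Otherwise $f_x(a)=\otp(\pi^{-1}[a]\cap x)$ defines a member of
${}^I\rho$ for every $x\leq\rho$. If $x<y\leq\rho$, then $f_x(a)<f_y(a)$
whenever $\pi(x)\in a$, and hence on a set in $W$. This embeds $\rho+1$
into ${}^I\rho/W$, which is impossible.
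\end{proof}

\begin{theorem}\label{thm:full}
Let $\kappa$ be supercompact and let $\alpha>0$ be an ordinal. There is
a nonempty small family $\UU$ of $\kappa$-complete ultrafilters on
$\alpha$ such that every $Y\in\bigcap\UU$ has order type $\alpha$.
\end{theorem}
\begin{proof}
Take $\theta<\kappa$ from Lemma~\ref{lem:kunen}. Let $D$ be the set of
all $\kappa$-complete ultrafilters on $\alpha$, and let $W$ be a fine
$\kappa$-complete ultrafilter on $I=[D]^{<\kappa}$. Choose a cardinal
$\Lambda\geq\kappa$ at least as large as the transitive closure of
$\{W,I,D,\mathcal P(\alpha)\}$. Let $j:V\to M$ be elementary, with
critical point $\kappa$, such that $j(\kappa)>\Lambda$ and
${}^\Lambda M\subseteq M$.

The objects $W$, $I$, $D$ and $j\restr\mathcal P(\alpha)$ belong to $M$.
In $M$, $W$ is a $\theta$-complete ultrafilter on a set of size less than
$j(\kappa)$. Since $j(\theta)=\theta$, elementarity gives
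\[
 M\models\text{``$W$ fixes $j(\alpha)$''}.
\]
The map $\pi:j(\alpha)\to D$ defined by
\[
 \pi(z)=\{A\subseteq\alpha:z\in j(A)\}
\]
also belongs to $M$. Lemma~\ref{lem:fine}, applied in $M$, gives
$\UU\in I$ such that $\pi^{-1}[\UU]$ has order type $j(\alpha)$.
If $Y\in\bigcap\UU$, then $\pi^{-1}[\UU]\subseteq j(Y)$. Hence $j(Y)$
has order type $j(\alpha)$, and $Y$ has order type $\alpha$.
\end{proof}

\section{Capture by a Hechler-type forcing}\label{sec:capture}

In this section $\kappa$ is supercompact.

\begin{definition}
A \emph{capture problem} is a pair $(\alpha,\F)$ such that
$\alpha<\kappa^+$ is indecomposable of cofinality $\kappa$,
$\F\subseteq\mathcal P(\alpha)$, and every ordinal $\gamma<\alpha$
captures $\F$.
\end{definition}

Fix a capture problem $(\alpha,\F)$, and take $\UU$ from
Theorem~\ref{thm:full}. There are pairwise disjoint sets $Y_U\in U$, for
$U\in\UU$: separate each pair of ultrafilters by complementary sets, and
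intersect the sets chosen for $U$. For $A\in\F$, put
\[
 \widehat A=\bigcup\{Y_U:U\in\UU,\ A\in U\}.
\]
There are at most $2^{|\UU|}<\kappa$ sets $\widehat A$. For each
$U\in\UU$ we have $A\in U$ if and only if $\widehat A\in U$, so
$A\mathbin{\triangle}\widehat A\notin U$.

Let $\N$ consist of all unions of fewer than $\kappa$ sets of the form
$A\mathbin{\triangle}\widehat A$, including the empty union. By
$\kappa$-completeness and the choice of $\UU$,
\begin{equation}\label{eq:large}
 \otp(\alpha\setminus N)=\alpha\qquad(N\in\N).
\end{equation}

Divide $\alpha$ into consecutive bounded intervals $J_\xi$, $\xi<\kappa$.
The family $\F$ has at most $\kappa$ traces on $J_\xi$. Since
$\kappa^{<\kappa}=\kappa$, the same is true of $\N$. Fix enumerations,
allowing repetitions,
\[
 \{J_\xi\setminus N:N\in\N\}=\{B_{\xi,\zeta}:\zeta<\kappa\}
 \qquad(\xi<\kappa).
\]

\begin{definition}
The conditions of $\D(\alpha,\F)$ are the pairs $(s,N)$ with \emph{stem}
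$s\in{}^{<\kappa}\kappa$ and \emph{side set} $N\in\N$. Put
$(s',N')\leq(s,N)$ if $s\subseteq s'$, $N\subseteq N'$, and
\[
 B_{\xi,s'(\xi)}\cap N=\varnothing
 \qquad(\xi\in\dom(s')\setminus\dom(s)).
\]
\end{definition}

The side set restricts future values of the stem, as the side function
does in Hechler forcing. The order depends on the choices made above, and
any choices will do.

\begin{lemma}\label{lem:closure}
The coordinatewise union of a small directed subset of $\D(\alpha,\F)$
is a lower bound for it. Conditions $(s,N)$ and $(s,N')$ have the common
extension $(s,N\cup N')$.
\end{lemma}
\begin{proof}
Let $(s^*,N^*)$ be the coordinatewise union of a small directed set $C$.
It is a condition, since $\kappa$ is regular. Let $(s,N)\in C$ and
$\xi\in\dom(s^*)\setminus\dom(s)$. Some $(s',N')\in C$ extends $(s,N)$
and has $\xi\in\dom(s')$. Hence
$B_{\xi,s^*(\xi)}=B_{\xi,s'(\xi)}$ is disjoint from $N$.
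The second assertion is immediate from the definition.
\end{proof}

\begin{lemma}\label{lem:capture}
$\D(\alpha,\F)$ adds a set $X\subseteq\alpha$ of order type $\alpha$
which captures $\F$.
\end{lemma}
\begin{proof}
Let $d$ be the union of the stems in the generic filter, and put
\[
 X=\bigcup_{\xi\in\dom(d)}B_{\xi,d(\xi)}.
\]
Consider a condition $(s,N)$ with $\dom(s)=\ell$, and let $\rho<\alpha$.
By \eqref{eq:large} and indecomposability, the set
$\bigcup_{\ell\leq\xi<\ell'}(J_\xi\setminus N)$ has order type at least
$\rho$ for all large $\ell'<\kappa$. Extend $s$ to a stem $s'$ of such a
length, with $B_{\xi,s'(\xi)}=J_\xi\setminus N$ at every new coordinate.
Then $(s',N)\leq(s,N)$ forces $\otp(X)\geq\rho$. By genericity, $X$ has
order type $\alpha$.

Let $A\in\F$. Some condition $(s,N)$ in the generic filter has
$A\mathbin{\triangle}\widehat A\subseteq N$. Put
$\gamma=\bigcup_{\xi\in\dom(s)}J_\xi$, an ordinal below $\alpha$.
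Then $X\cap N\subseteq\gamma$, so
\[
 A\cap X=\bigl((A\cap\gamma)\cup(\widehat A\setminus\gamma)\bigr)\cap X.
\]
There are at most $\kappa$ triples $(\gamma,A\cap\gamma,\widehat A)$,
and therefore at most $\kappa$ sets $A\cap X$.
\end{proof}

\section{The capture iteration}\label{sec:iteration}

Let $\kappa$ be supercompact in $V$, let $G\subseteq\Prep$ be generic,
and work in $V[G]$.

\begin{definition}\label{def:iteration}
We define a ${<}\kappa$-support iteration
$\langle\PP_\eta:\eta\leq\lambda\rangle$ together with an increasing
continuous sequence
$\langle\lambda_\varepsilon:\varepsilon\leq\kappa^{++}\rangle$, where
$\lambda_0=0$ and $\lambda=\lambda_{\kappa^{++}}$.

Given $\PP_{\lambda_\varepsilon}$, choose $\lambda_{\varepsilon+1}$ and
a list
$\langle(\alpha_\eta,\dot F_\eta):
\lambda_\varepsilon\leq\eta<\lambda_{\varepsilon+1}\rangle$
of all pairs $(\alpha,\dot F)$ such that $\alpha<\kappa^+$ and $\dot F$
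is a nice $\PP_{\lambda_\varepsilon}$-name for a subset of
$\kappa^+\times\alpha$. In the extension by $\PP_\eta$, let $\F_\eta$ be
the family of sections $\{x:(i,x)\in F_\eta\}$, $i<\kappa^+$.
The iterand at $\eta$ is $\D(\alpha_\eta,\F_\eta)$ if
$(\alpha_\eta,\F_\eta)$ is a capture problem, and is
$\D(\kappa,\varnothing)$ otherwise.
\end{definition}

A ${<}\kappa$-support iteration of ${<}\kappa$-directed closed orders is
${<}\kappa$-directed closed \cite[Section~7]{Cummings}. Thus, inductively,
Lemma~\ref{lem:closure} and Fact~\ref{fact:laver} show that $\kappa$ is
supercompact after each $\PP_\eta$. In particular, the next iterand is
always defined.

The next two lemmas use the standard arguments given for Hechler
iterations in \cite[Section~8]{Fernandes}.

\begin{lemma}\label{lem:cc}
$\PP_\lambda$ is $\kappa^+$-cc. Consequently it preserves cardinals and
cofinalities.
\end{lemma}
\begin{proof}
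Given $p_0$, choose $p_{n+1}\leq p_n$ so that $p_{n+1}\restr\eta$ decides
the stem of $p_n(\eta)$ for every $\eta\in\dom(p_n)$. This is possible by
closure, since stems belong to $V[G]$ and domains are small. Define $q$
on $\bigcup_n\dom(p_n)$ by letting $q(\eta)$ name the coordinatewise
union of the $p_n(\eta)$. By induction on $\eta$ and
Lemma~\ref{lem:closure}, $q$ is a condition below every $p_n$. Moreover,
$q\restr\eta$ decides the stem of $q(\eta)$ for each $\eta\in\dom(q)$.

Now consider $\kappa^+$ conditions whose stems are decided in this way.
By the $\Delta$-system lemma and $\kappa^{<\kappa}=\kappa$, two of them
have the same stems at all common coordinates. Taking the union of the
side sets at those coordinates gives a common extension.
\end{proof}

\begin{lemma}\label{lem:localization}
In the extension by $\PP_\lambda$, let $(\alpha,\F)$ be a capture problem
with $|\F|\leq\kappa^+$. Then $\F$ is captured by a subset of $\alpha$ of
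order type $\alpha$.
\end{lemma}
\begin{proof}
We may assume $\F\ne\varnothing$, so $\F$ is the family of sections of
some $F\subseteq\kappa^+\times\alpha$. By Lemma~\ref{lem:cc}, a nice name
for $F$ involves at most $\kappa^+$ conditions. Their domains are small
and $\cf(\lambda)=\kappa^{++}$, so it is a nice
$\PP_{\lambda_\varepsilon}$-name for some $\varepsilon<\kappa^{++}$.
Hence $(\alpha,\F)=(\alpha_\eta,\F_\eta)$ for some $\eta$. Since cardinals
and cofinalities are preserved, this pair is already a capture problem
after $\PP_\eta$. Lemma~\ref{lem:capture} supplies the required set at
stage $\eta$. Its order type and the traces of $\F$ on it are unchanged
by the later coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forcing}]
It remains to verify $\CP(\kappa)$ after $\PP_\lambda$. In that model
$\kappa$ is inaccessible. In particular, a union of fewer than $\kappa$
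sets capturing a family also captures it.

We induct on $\alpha<\kappa^+$, the case $\alpha\leq1$ being trivial.
Let $\F\subseteq\mathcal P(\alpha)$ have size at most $\kappa^+$.
Divide $\alpha$ into consecutive intervals with the order types
$\gamma_\xi$, $\xi<\chi$, of \eqref{eq:sum}. By the induction hypothesis,
the $\xi$th interval has a subset $X_\xi$ of order type $\gamma_\xi$
which captures $\F$. The set $X=\bigcup_{\xi<\chi}X_\xi$ has order type
$\alpha$. If $\chi<\kappa$, it captures $\F$.

Otherwise $\alpha$ is indecomposable of cofinality $\kappa$, and every
proper initial segment of $X$ captures $\F$. Let $e:\alpha\to X$ be the
increasing enumeration. Then $(\alpha,\{e^{-1}[A]:A\in\F\})$ is a capture
problem. If $X'$ is given for it by Lemma~\ref{lem:localization}, then
$e[X']$ has order type $\alpha$ and captures $\F$.
\end{proof}

\section{Returning to the ground model}\label{sec:descent}

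For $R\subseteq[\kappa^+]^2$, call $H$ an \emph{$R$-clique} if
$[H]^2\subseteq R$.

\begin{lemma}\label{lem:closed-descent}
Let $0<\alpha<\kappa^+$. If a condition in a ${<}\kappa$-closed order
forces that there is an $R$-clique of order type $\alpha$, then there is
one in the ground model.
\end{lemma}
\begin{proof}
Let $\dot e$ name its increasing enumeration, and write
$\alpha=\{a_\xi:\xi<\kappa\}$. Below the given condition, choose a
decreasing sequence $\langle p_\xi:\xi<\kappa\rangle$ such that $p_\xi$
decides $\dot e(a_\xi)$, say as $e(a_\xi)$. Any two of these decisions
are made by a single condition. Hence $e$ is increasing and its range is
an $R$-clique.
\end{proof}

We turn to the preparation. Let $\kappa$ be supercompact and work in $V$.
We shall use the following criterion for compatibility in $\Prep$.
If $q\in\Prep_b$ and
\begin{equation}\label{eq:amalgamation}
 q\leq r\restr b,\qquad q\leq r'\restr b,\qquad
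 \dom(r)\cap\dom(r')\subseteq b,
\end{equation}
then $q\cup(r\restr[b,\kappa))\cup(r'\restr[b,\kappa))$ is a common
extension of $r$ and $r'$.

For $Z\subseteq\kappa^+\times\Prep$ and a generic $G\subseteq\Prep$, put
\[
 Z[G]=\{x:(\exists r\in G)\ (x,r)\in Z\}.
\]
Say that $Z$ \emph{reaches} an ordinal $\sigma$ if some condition forces
$\otp(Z[\dot G])\geq\sigma$. For $g:\kappa\to\kappa$, call
$E\subseteq\kappa$ \emph{$g$-thick} if $[\beta,g(\beta))\subseteq E$ for
unboundedly many $\beta<\kappa$. Thick sets will give separate
applications of the induction hypothesis disjoint room for their supports.

\begin{lemma}\label{lem:linked}
For every $\alpha<\kappa^+$ there is $\alpha^\dagger$, with
$0<\alpha^\dagger<\kappa^+$, such that the following holds. If
$Z\subseteq\kappa^+\times\Prep$ reaches $\alpha^\dagger$, there are
$b<\kappa$ and $g:\kappa\to\kappa$ such that, for every $g$-thick $E$,
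some $L\subseteq Z$ satisfies:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\otp(\dom(L))\geq\alpha$;
\item the conditions in $\ran(L)$ are pairwise compatible;
\item $\dom(r)\subseteq b\cup E$ for every $r\in\ran(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We induct on $\alpha$. For $\alpha\leq1$, take $\alpha^\dagger=1$, let
$L$ consist of a single pair $(x,r)\in Z$, and let $b$ bound $\dom(r)$.

For $\alpha>1$, write $\alpha$ as in \eqref{eq:sum} and put
$\sigma=\sup_{\xi<\chi}\gamma_\xi^\dagger$. The preparation preserves
$\kappa^+$ and the inaccessibility of $\kappa$. By
Lemma~\ref{lem:robust}, it forces that there is a least robust ordinal
above $\sigma$. Since $|\Prep|=\kappa$, some $\alpha^\dagger<\kappa^+$
bounds all possible values of this ordinal.

Suppose that $Z$ reaches $\alpha^\dagger$. We first find $b<\kappa$,
$q\in\Prep_b$ and an ordinal $\delta$ of cofinality $\kappa$ such that,
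with
\[
 Z(\beta,\delta',\delta'')=
 \{(x,r)\in Z:\delta'\leq x<\delta''\ \wedge\ q\leq r\restr\beta\},
\]
we have
\begin{equation}\label{eq:reach}
 (\forall\beta<\kappa)(\forall\delta'<\delta)(\exists\delta''<\delta)
 \quad Z(\beta,\delta',\delta'')\text{ reaches }\sigma.
\end{equation}

To find them, pass to an extension $V[G]$ in which $Z[G]$ has a subset
$H$ of robust order type $\tau>\sigma$. For $x\in H$ choose $r_x\in G$
with $(x,r_x)\in Z$. Let $\beta<\kappa$ be inaccessible in $V$. Since
$\Prep_\beta$ is small, the map $x\mapsto r_x\restr\beta$ takes countably
many values on some $H_\beta\subseteq H$ of order type $\tau$. These
values belong to $G$, so there is a decreasing $\omega$-sequence in $G$
which eventually extends each of them. By countable closure, that
sequence belongs to $V$ and has a lower bound. Restricting the bound to
$\beta$ gives $q_\beta\in\Prep_\beta$ with
\[
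 q_\beta\leq r_x\restr\beta\qquad(x\in H_\beta).
\]
The domain of $q_\beta$ is bounded in $\beta$. The inaccessibles of $V$
remain stationary in $\kappa$, because $\Prep$ is $\kappa$-cc. By the
pressing-down lemma, there is $b<\kappa$ such that $q_\beta\in\Prep_b$ for
stationarily many $\beta$. As $\Prep_b$ is small, a single $q$ equals
$q_\beta$ for unboundedly many $\beta$. Put $\delta=\sup(H)<\kappa^+$.
It has cofinality $\kappa$ in $V[G]$, and hence in $V$.

Given $\beta<\kappa$ and $\delta'<\delta$, choose $\beta'\geq\beta$ with
$q_{\beta'}=q$. The set $H_{\beta'}$ is cofinal in $\delta$, and
$H_{\beta'}\setminus\delta'$ has order type $\tau>\sigma$. So
$H_{\beta'}\cap[\delta',\delta'')$ has order type at least $\sigma$ for
some $\delta''<\delta$. This set is contained in
$Z(\beta,\delta',\delta'')[G]$, so $Z(\beta,\delta',\delta'')$ reaches
$\sigma$. This proves \eqref{eq:reach}, which is a statement of $V$ about
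$q$ and $\delta$.

From now on we work in $V$. By \eqref{eq:reach} and $\cf(\delta)=\kappa$,
there is an increasing sequence $\langle\delta_\beta:\beta<\kappa\rangle$
below $\delta$ such that each
\[
 Z_\beta=Z(\beta,\delta_\beta,\delta_{\beta+1})
\]
reaches $\sigma$. For $\beta<\kappa$ and $\xi<\chi$, let $b_{\beta,\xi}$
and $g_{\beta,\xi}$ be given by the induction hypothesis for $\gamma_\xi$
and $Z_\beta$. By diagonalization, choose $g:\kappa\to\kappa$ eventually
dominating every $g_{\beta,\xi}$ and satisfying
\[
 g(\beta)>\beta,\qquad g(\beta)\geq b_{\beta,\xi}
 \quad(\xi<\chi,\ \xi\leq\beta).
\]

Let $E$ be $g$-thick. Choose an unbounded $C\subseteq\kappa\setminus b$
such that the intervals $[\beta,g(\beta))$, $\beta\in C$, are pairwise
disjoint subsets of $E$. Split $C$ into disjoint unbounded sets $C_*$ and
$C_\xi$, $\xi<\chi$. Let $\beta_\xi$ be the $\xi$th element of $C_*$, so
that $\xi\leq\beta_\xi$, and put
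\[
 E_\xi=\bigcup_{\beta\in C_\xi}[\beta,g(\beta)).
\]
This set is $g_{\beta_\xi,\xi}$-thick. Hence there is
$L_\xi\subseteq Z_{\beta_\xi}$ satisfying (i)--(iii) for $\gamma_\xi$,
$b_{\beta_\xi,\xi}$ and $E_\xi$. Put $L=\bigcup_{\xi<\chi}L_\xi$.

We have $\dom(L_\xi)<\dom(L_\zeta)$ for $\xi<\zeta$, which gives (i).
If $r\in\ran(L_\xi)$, then $q\leq r\restr\beta_\xi$. In particular
$q\leq r\restr b$ and $\dom(r)\cap\beta_\xi\subseteq b$. Since also
$\dom(r)\subseteq g(\beta_\xi)\cup E_\xi$,
\[
 \dom(r)\setminus b\subseteq[\beta_\xi,g(\beta_\xi))\cup E_\xi.
\]
The sets on the right are contained in $E$, which gives (iii). They are
disjoint for distinct $\xi$, so conditions from distinct $L_\xi$ satisfy
\eqref{eq:amalgamation} and are compatible. Conditions from the same
$L_\xi$ are compatible by its choice. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Take $\alpha^\dagger$ from Lemma~\ref{lem:linked}. By
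Lemma~\ref{lem:closed-descent}, applied after $\Prep$, there are
$r_0\in\Prep$ and an $\Prep$-name $\dot H$ such that $r_0$ forces $\dot H$
to be an $R$-clique of order type $\alpha^\dagger$. The set
\[
 Z=\{(x,r)\in\kappa^+\times\Prep:
       r\leq r_0\ \wedge\ r\Vdash x\in\dot H\}
\]
reaches $\alpha^\dagger$. Let $L\subseteq Z$ be given by
Lemma~\ref{lem:linked} with $E=\kappa$. For distinct $x,y\in\dom(L)$,
some condition below $r_0$ forces both points into $\dot H$, so
$\{x,y\}\in R$. Thus $\dom(L)$ is an $R$-clique in $V$ of order type at
least $\alpha$.
\end{proof}

\section{Proof of the main theorem}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In $V$, fix $\mu<\kappa$ and $c:[\kappa^+]^2\to\mu$, and take
$\alpha^\dagger$ from Theorem~\ref{thm:descent}. Force with
$\Prep*\dot\PP_\lambda$. This order is countably closed and preserves
$\kappa^+$, and by Theorem~\ref{thm:forcing} it forces $\CP(\kappa)$.
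In the extension, Theorem~\ref{thm:combinatorial} gives a set $H$ of
order type $\alpha^\dagger$ and a countable $a\subseteq\mu$ with
$c''[H]^2\subseteq a$. If $\mu$ is finite, $a$ may be taken to be a
singleton.

By countable closure, $a\in V$. Apply Theorem~\ref{thm:descent} to
$R=c^{-1}[a]$. It gives a set $H'\in V$ of order type $\alpha$ with
$c''[H']^2\subseteq a$. This proves both (1) and (2).
\end{proof}

Supercompactness is used for Theorem~\ref{thm:full} and to keep that
theorem available along the iteration. We do not know whether the
conclusion of Theorem~\ref{thm:main} holds at every measurable cardinal.

\end{document}
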